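\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\swapnumbers

\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}

\numberwithin{Lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RR}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Parametric integrals and Riemann maps]{Failure of o-minimality for parametric integrals and Riemann maps over quasi-analytic Denjoy-Carleman classes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a parametric integral of a function definable in an o-minimal structure need not be definable in any o-minimal structure, and that the same is true of the Riemann map of a definable Jordan domain. Both examples come from an explicit series of simple fractions whose poles lie between curves along which the series is quasi-analytic.
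\end{abstract}

\maketitle

\tableofcontents
\parindent = 0pt

\section{Introduction}

O-minimal structures on the real field are a standard setting for tame geometry and analysis. Their definable functions are stable under algebraic operations, composition, limits and differentiation. They need not be stable under integration, since the logarithm is not semialgebraic. One therefore allows the structure to grow, and arrives at the {\em integration problem}: given an o-minimal structure $\RR,$ is there an o-minimal expansion of $\RR$ that defines all the parametric integrals
$$s\longmapsto\int F(s,\tau)\,d\tau$$
with $F$ definable in $\RR$? In the language of Kaiser \cite{kaisermeasure}, this is the question of the tameness of Lebesgue measure. It also arises in the study of tameness in quantum field theory \cite{dgs}.

\medskip
The known results point towards a positive answer. Speissegger \cite{speissegger} proved that antiderivatives of definable functions of one variable can be added to any o-minimal structure. Lion-Rolin \cite{lionrolin} and Comte-Lion-Rolin \cite{clr} proved that parametric integrals of globally subanalytic functions are definable in the o-minimal structure $\R_{\mathrm{an},\exp},$ and Cluckers-Miller \cite{cluckersmiller} showed that the algebra generated by these functions and their logarithms is stable under integration. There is a parallel question for conformal maps and for the Dirichlet problem. Kaiser \cite{kaiserriemann, kaiserdirichlet} obtained o-minimality in both cases for bounded semianalytic plane domains whose angles at singular boundary points are irrational multiples of $\pi.$

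\medskip
On the negative side, Rolin, Speissegger and Wilkie \cite{rsw} showed that each quasi-analytic Denjoy-Carleman class $C^M$ generates an o-minimal structure $\R_M,$ and that two such structures may have no common o-minimal expansion. Other incompatible pairs are due to Rolin-Sanz-Sch\"afke \cite{rss} and Le Gal \cite{legal}. In those examples, the function that destroys o-minimality is chosen for that purpose. An integral or a Riemann map is instead determined by data already in the structure, and we are not aware of an earlier counterexample for either operation.

\medskip
We show that counterexamples occur over the structures $\R_M$ themselves. Our only additional hypothesis on the sequence $M=\{m_p\}$ is
\begin{equation}\label{growth}
\limsup_{p\to\infty}\frac{\log m_p}{p\log p}>1 .
\end{equation}
It means that some Gevrey class of order greater than $2$ does not contain $C^M.$ Every quasi-analytic Denjoy-Carleman class is contained in a quasi-analytic one satisfying \eqref{growth}; see Lemma \ref{widen}. Our main result answers the integration problem in the negative.

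\begin{Theorem}\label{integral}
Let $C^M$ be a quasi-analytic class satisfying \eqref{growth}. There is a real analytic function $F:\R^2\to\R,$ definable in the o-minimal structure $(\R_M,\exp),$ such that $(1+\tau^2)F(s,\tau)$ is bounded and
$$I(s)=\int_\R F(s,\tau)\,d\tau$$
is a real analytic function with infinitely many changes of sign. In particular, $I$ is not definable in any o-minimal structure. Moreover, every expansion of $\R_M$ that is closed under parametric integration defines $\Z.$
\end{Theorem}

For conformal maps, the data can be taken in the polynomially bounded structure $\R_M.$

\begin{Theorem}\label{riemann}
Let $C^M$ be a quasi-analytic class satisfying \eqref{growth}. There is a bounded Jordan domain $\Omega\subset\C,$ definable in $\R_M$ and with analytic boundary outside four points, such that no conformal map of the unit disc onto $\Omega$ is definable in any o-minimal structure. The same is true of the harmonic extension to $\Omega$ of a certain continuous function on $\partial\Omega$ definable in $\R_M.$
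\end{Theorem}

Both theorems are deduced from the following construction.

\begin{Theorem}\label{series}
Let $M$ satisfy \eqref{growth}. There are an odd integer $k\ge1,$ a number $0<\beta<1$ and a sequence $\{a_n\}_{n\geq1}$ with
$$a_1\geq 6,\qquad a_{n+1}\geq 2a_n,\qquad \sum_n e^{-a_n^\beta}\leq\frac1{100},$$
such that, for every choice of $c_n\in[-1,1],$ the function
\begin{equation}\label{u}
u(s)=\sum_{n\geq1}\frac{c_n\,e^{-a_n^\beta}}{(s-a_n)^2+1}
\end{equation}
has these properties:
\begin{enumerate}
\item It is meromorphic on $\C$ and real on $\R.$ Its poles are simple and lie among the points $a_n\pm i.$ Its residue at $a_n+i$ is $c_ne^{-a_n^\beta}/(2i).$
\item On the lines $\im s=0$ and $\im s=\pi,$ we have $|u|\leq 1/100,$ $|u'|\leq 1/50$ and $u(s)=O(|s|^{-2}).$ On these lines, the series for $u$ and $u'$ converge uniformly in $s$ and in $\{c_n\}.$
\item For $\eta=0$ and $\eta=\pi,$ the function $x\mapsto u(x^{-k}+i\eta),$ given the value $0$ at $x=0,$ belongs to $C^M(\R).$
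\end{enumerate}
\end{Theorem}

By (3), the restrictions of $u$ to the axis and to the edges of the strip $|\im s|<\pi$ are definable in $\R_M,$ although there are infinitely many poles between these lines. An integral over the edges isolates the contribution of the poles. The contribution of each pole decays exponentially along the strip, whereas the residues decay subexponentially. Each pair of poles therefore dominates near its own location, and the signs of the $c_n$ become visible.

\medskip
The idea behind Theorem \ref{series} is that of Acquistapace, Broglia, Bronshtein, Nicoara and Zobin \cite{abbnz}, who used it to disprove Weierstrass preparation in quasi-analytic classes. They take a lacunary series of simple fractions, of the kind introduced by Borel \cite{borel}, and match each residue with the distance from its pole to a given set. The series then lies in a prescribed class on that set, while a single term dominates near each pole. Their set is a half-line, and ours consists of curves that are tangent at infinity and pass on both sides of the poles. Quasi-analytic sequences with long plateaux, as in Lemma \ref{widen}, were used for other purposes by Belotto da Silva-Bierstone-Kiro \cite{bbk} and, in their recent work on Noetherianity, by Belotto da Silva-Kiro \cite{bk}.

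\medskip
Our examples do not decide the integration problem for $\R_{\mathrm{an},\exp},$ or for classes that fail \eqref{growth}, such as Denjoy's class $m_p=(\log(p+e))^p.$ Note also that the integrand in Theorem \ref{integral} involves the exponential function. We make no claim about integrands definable in $\R_M$ alone.

\medskip
Section 2 fixes the notation and states the results that we quote. Section 3 shows that classes satisfying \eqref{growth} exist and draws two consequences of this condition. Sections 4 and 5 derive Theorems \ref{integral} and \ref{riemann} from Theorem \ref{series}, which is proved in Section 6.

\section{Preliminaries}

{\it Denjoy-Carleman classes}. We use the conventions of \cite{abbnz, thilliez}. Throughout, $M=\{m_p\}_{p\geq0}$ is a nondecreasing sequence with $m_0=1$ such that
\begin{equation}\label{standing}
\frac{m_{p+1}}{m_p}\ \text{ is nondecreasing}\qquad\text{and}\qquad \sup_{p\geq1}\Big(\frac{m_{p+1}}{m_p}\Big)^{1/p}<\infty .
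\end{equation}
The first condition implies that $m_p^{1/p}$ is nondecreasing.

\begin{Definition}
For an open set $U\subset\R^n,$ the class $C^M(U)$ consists of the smooth functions $f:U\to\C$ for which there are $A,B>0$ with
$$|D^\alpha f(x)|\leq |\alpha|!\,AB^{|\alpha|}m_{|\alpha|}\qquad(x\in U,\ \alpha\in\N^n).$$
The class is {\em quasi-analytic} if
\begin{equation}\label{quasi}
\sum_{p\geq1}\frac{m_{p-1}}{p\,m_p}=\infty .
\end{equation}
\end{Definition}

The Gevrey class of order $\sigma$ corresponds to $m_p=p!^{\,\sigma-1}.$ Since $m_p\geq1,$ a function analytic near a compact interval is of class $C^M$ near that interval. We measure the growth of $M$ by the function
$$\varphi(\xi)=\sup_{p\geq0}\frac{\xi^p}{m_p},\qquad \xi\geq1 .$$
Thus $\varphi\geq1$ and $\xi^p\leq\varphi(\xi)\,m_p$ for all $p.$

\medskip
{\it O-minimal structures}. A {\em structure} always means an expansion of the real field, and {\em definable} means definable with parameters. We identify $\C$ with $\R^2.$ A structure is {\em o-minimal} if each definable subset of $\R$ is a finite union of points and intervals.

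\begin{Definition}
The structure $\R_M$ is generated by the restrictions to $[-1,1]^n,$ $n\geq1,$ of all real functions of class $C^M$ on a neighborhood of $[-1,1]^n.$
\end{Definition}

\begin{Definition}
A structure is {\em closed under parametric integration} if $s\mapsto\int_\R F(s,\tau)\,d\tau$ is definable whenever $F:\R^n\times\R\to\R$ is definable and $F(s,\cdot)$ is integrable for every $s.$
\end{Definition}

We shall use three results from model theory.

\begin{Theorem}[Rolin-Speissegger-Wilkie \cite{rsw}]\label{RSW}
If $C^M$ is quasi-analytic, then $\R_M$ is o-minimal and polynomially bounded.
\end{Theorem}

\begin{Theorem}[Speissegger \cite{speissegger}]\label{Sp}
If $\RR$ is o-minimal, then so is $(\RR,\exp).$
\end{Theorem}

\begin{Theorem}[Hieronymi \cite{hieronymi}]\label{Hi}
Suppose that a structure defines a closed discrete set $X\subset\R$ and a function $X\to\R$ whose image is dense in some nonempty open interval. Then it defines $\Z.$
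\end{Theorem}

{\it Conformal maps}. We need two theorems of Carath\'eodory; see \cite[Chapters 1 and 2]{pommerenke}. By the {\em extension theorem}, a conformal map of the unit disc onto a Jordan domain extends to a homeomorphism of the closures.

\smallskip
For the {\em kernel theorem}, let $D_\nu$ and $D$ be simply connected proper subdomains of $\C$ containing $0.$ Suppose that each compact subset of $D$ lies in $D_\nu$ for large $\nu,$ and that each point of $\partial D$ is a limit of points $w_\nu\in\partial D_\nu.$ Normalize the conformal maps of the unit disc onto these domains to fix $0$ with positive derivative. Then the maps onto $D_\nu$ converge locally uniformly to the map onto $D.$

\section{Quasi-Analytic Classes beyond Gevrey Order Two}

Condition \eqref{quasi} asks the quotients $m_p/m_{p-1}$ to be small, and condition \eqref{growth} asks them to be large. The two are compatible because they can be met on different ranges of $p.$

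\begin{Lemma}\label{widen}
Every quasi-analytic class $C^N$ is contained in a quasi-analytic class $C^M$ that satisfies \eqref{growth}.
\end{Lemma}

\begin{proof}
Write $N=\{n_p\}$ and $\nu_p=n_p/n_{p-1}\geq1.$ Put $q_1=1.$ Given $q_j,$ choose an integer $q_{j+1}>q_j$ such that
$$\sum_{q_j\leq p<q_{j+1}}\frac1{p\,\max(\nu_p,q_j^4)}\geq1 .$$
This is possible because $\max(\nu_p,q_j^4)\leq q_j^4\nu_p$ and $\sum 1/(p\nu_p)$ diverges. Set
$$\alpha_p=\max(\nu_p,q_j^4)\quad\text{for } q_j\leq p<q_{j+1},\qquad m_p=\alpha_1\cdots\alpha_p .$$
The sequence $\alpha_p$ is nondecreasing and $\nu_p\leq\alpha_p\leq p^4\nu_p.$ Hence $M$ satisfies \eqref{standing} and $C^N\subset C^M.$ The choice of the $q_j$ gives \eqref{quasi}. Finally, $m_{2q_j}\geq q_j^{4q_j},$ so the upper limit in \eqref{growth} is at least $2.$
\end{proof}

Condition \eqref{growth} enters the construction only through the next lemma.

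\begin{Lemma}\label{phi}
Let $M$ satisfy \eqref{growth}. There are an odd integer $k\geq1$ and a number $0<\beta<1$ such that
$$\liminf_{a\to\infty}\ a^{-\beta}\log\varphi\big(a^{1+1/k}\big)=0 .$$
\end{Lemma}

\begin{proof}
There is $\gamma>1$ such that $m_q\geq q^{\gamma q}$ for infinitely many $q.$ Choose an odd $k$ with $\lambda:=1+1/k<\gamma,$ and then $\beta$ with $\lambda/\gamma<\beta<1.$

\smallskip
Take one of these $q$ and put $\xi=q^\gamma.$ If $p\geq q,$ then $m_p^{1/p}\geq m_q^{1/q}\geq\xi,$ so $\xi^p/m_p\leq1.$ If $p\leq q,$ then $\xi^p/m_p\leq\xi^q.$ Therefore $\varphi(\xi)\leq\xi^q.$ For $a=\xi^{1/\lambda},$ this reads
$$0\leq\log\varphi(a^\lambda)\leq\lambda\,a^{\lambda/\gamma}\log a ,$$
and the right side is $o(a^\beta)$ as $q\to\infty.$
\end{proof}

We shall use property (3) of Theorem \ref{series} in the following form.

\begin{Proposition}\label{definable}
Let $u$ be as in Theorem \ref{series}. The functions $\tau\mapsto u(\tau)$ and $\tau\mapsto u(\tau+i\pi)$ on $\R$ are definable in $\R_M.$
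\end{Proposition}

\begin{proof}
Both functions are analytic near $[-1,1],$ so their restrictions to this interval are definable. Since $k$ is odd, $x\mapsto x^{-k}$ is a semialgebraic bijection of $[-1,1]\setminus\{0\}$ onto $\{|\tau|\geq1\}.$ Definability on $\{|\tau|\geq1\}$ follows by applying property (3) to real and imaginary parts.
\end{proof}

\section{Failure of O-Minimality for Parametric Integrals}

For real $a$ and $t,$ put
$$b_a(s)=\frac1{(s-a)^2+1},\qquad \kappa(t)=\frac{\sin1}{2(\cosh t-\cos1)} .$$
The function $\kappa$ is positive and has a strict maximum at $0.$ The inequality $\cosh t-\cos1\geq(1-\cos1)\cosh t$ gives
\begin{equation}\label{decay}
0<\kappa(t)\leq2\kappa(0)\,e^{-|t|}.
\end{equation}
The next identity turns the slowly decaying function $b_a$ into a translate of $\kappa.$

\begin{Lemma}\label{residue}
For all real $a$ and $s,$
$$b_a(s)+\frac1\pi\int_\R\frac{\im b_a(\tau+i\pi)}{1+e^{s-\tau}}\,d\tau=\kappa(s-a).$$
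\end{Lemma}

\begin{proof}
Integrate $b_a(z)/(1-e^{s-z})$ counterclockwise around the rectangle $|\re z|\leq R,$ $|\im z|\leq\pi.$ The vertical sides contribute $O(R^{-2}).$ On the horizontal sides $z=\tau\pm i\pi,$ the denominator is $1+e^{s-\tau},$ and the two values of $b_a$ are conjugate. As $R\to\infty,$ the integral therefore tends to
$$-2i\int_\R\frac{\im b_a(\tau+i\pi)}{1+e^{s-\tau}}\,d\tau .$$
The poles inside are $s$ and $a\pm i.$ The residue at $s$ is $b_a(s).$ With $r=e^{s-a},$ the other two residues add up to
$$\frac1{2i}\Big(\frac1{1-re^{-i}}-\frac1{1-re^{i}}\Big)=-\frac{r\sin1}{1-2r\cos1+r^2}=-\kappa(s-a).$$
The residue theorem gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integral}]
The structure $(\R_M,\exp)$ is o-minimal by Theorems \ref{RSW} and \ref{Sp}. Let $\{r_n\}$ enumerate the rational numbers in $[1/2,1],$ and let $u$ be the function \eqref{u} with $c_n=(-1)^nr_n.$ Define
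$$F(s,\tau)=\frac1\pi\left(\frac{u(s)}{1+\tau^2}+\frac{\im u(\tau+i\pi)}{1+e^{s-\tau}}\right).$$
By properties (1) and (2) in Theorem \ref{series}, $F$ is real analytic on $\R^2$ and $(1+\tau^2)F$ is bounded. By Proposition \ref{definable}, $F$ is definable in $(\R_M,\exp).$

\smallskip
The integral of $|b_a(\tau+i\pi)|$ over $\R$ is finite and independent of $a,$ so we may integrate term by term. Lemma \ref{residue} yields
\begin{equation}\label{I}
I(s)=\sum_{n\geq1}(-1)^nr_n\,e^{-a_n^\beta}\,\kappa(s-a_n).
\end{equation}
Since $\kappa$ extends to a bounded holomorphic function on $|\im t|<1/2,$ the function $I$ is real analytic.

\smallskip
If $j\neq n$ and $|t|\leq1,$ then $|a_n+t-a_j|\geq a_n/2-1.$ By \eqref{decay}, the terms of \eqref{I} with index $j\neq n$ contribute $O(e^{-a_n/2})$ in total at $s=a_n+t.$ As $\beta<1,$ we obtain
\begin{equation}\label{bump}
e^{a_n^\beta}I(a_n+t)=(-1)^nr_n\,\kappa(t)+o(1)\qquad(n\to\infty),
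\end{equation}
uniformly for $|t|\leq1.$ Thus $I(a_n)$ has the sign $(-1)^n$ for all large $n.$ The set $\{I>0\}$ has infinitely many components, so no o-minimal structure defines $I.$

\smallskip
Now let $\RR$ be an expansion of $\R_M$ closed under parametric integration. It defines $\log s=\int_1^s d\tau/\tau$ for $s\geq 1,$ hence $\exp,$ hence $F,$ and hence $I.$ It therefore defines the set
$$X=\{s\geq1: I'(s)=0\}$$
and the function $g(s)=e^{s^\beta}|I(s)|$ on $X.$ The set $X$ is closed and discrete because $I$ is analytic and not constant.

\smallskip
Let $s_n$ be a point where $|I|$ attains its maximum on $[a_n-1,a_n+1].$ Since $\kappa(\pm1)<\kappa(0)$ and $r_n\geq1/2,$ formula \eqref{bump} shows that, for large $n,$ the point $s_n$ is interior and $I(s_n)\neq0.$ So $s_n\in X.$ Moreover $s_n^\beta-a_n^\beta\to0,$ and \eqref{bump} gives
$$g(s_n)=r_n\kappa(0)+o(1).$$
The closure of $g(X)$ thus contains $[\kappa(0)/2,\kappa(0)].$ By Theorem \ref{Hi}, $\RR$ defines $\Z.$
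\end{proof}

The unbounded domain of integration plays no role, and the example can be restated in terms of areas.

\begin{Proposition}
Under the hypotheses of Theorem \ref{integral}, there is a family $\{Y_s\}_{s\in\R}$ of open subsets of a fixed square, definable in $(\R_M,\exp),$ whose area function is not definable in any o-minimal structure.
\end{Proposition}

\begin{proof}
For $|t|<1,$ put $\tau=t/(1-|t|),$ so that $d\tau=(1+|\tau|)^2dt.$ The function $\widetilde F(s,t)=(1+|\tau|)^2F(s,\tau)$ is continuous, definable and bounded. Choose $\varepsilon>0$ with $\varepsilon|\widetilde F|<1$ and set
$$Y_s=\{(t,y):\ |t|<1,\ 0<y<1+\varepsilon\widetilde F(s,t)\}.$$
The area of $Y_s$ is $2+\varepsilon I(s).$
\end{proof}

\section{Failure of O-Minimality for the Riemann Map}

In this section, $c=\{c_n\}$ ranges over the sequences of zeros and ones, with the product topology. We write $u_c$ for the function \eqref{u} and set
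$$P_c(s)=s+u_c(s),\qquad S=\{s\in\C:|\im s|<\pi\}.$$
By property (2) in Theorem \ref{series}, the functions $P_c(\tau)$ and $\re P_c(\tau+i\pi)$ are increasing analytic bijections of $\R,$ with derivatives between $49/50$ and $51/50.$ Consequently the curve $P_c(\R+i\pi)$ is the graph of an analytic function $h_c$ on $\R,$ with $|h_c-\pi|\leq1/100.$ Define
$$H_c(\xi)=\begin{cases}(1+\xi)\big(h_c(0)+u_c(-1/\xi)\big),& -1\leq\xi<0,\\ h_c(\xi),&\xi\geq0,\end{cases}$$
and
$$D_c=\{\xi+i\eta:\ \xi>-1,\ |\eta|<H_c(\xi)\}.$$
The function $H_c$ is continuous, vanishes at $-1,$ and satisfies $0<H_c<4$ elsewhere. So $D_c$ is a Jordan domain in the Riemann sphere, and its boundary is analytic except possibly at $-1,$ $\pm ih_c(0)$ and $\infty.$ It is definable in $\R_M$ by Proposition \ref{definable}.

\smallskip
The left end of $D_c$ is shaped so that the domain determines the values of $u_c$ on a real half-line:
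\begin{equation}\label{recover}
u_c(s)=\frac{H_c(-1/s)}{1-1/s}-H_c(0)\qquad(s>1).
\end{equation}

Let $\Phi_c:S\to D_c$ be the conformal map with $\Phi_c(0)=0$ and $\Phi_c'(0)>0.$ By uniqueness it commutes with complex conjugation. Hence it maps $\R$ increasingly onto $(-1,\infty),$ and the upper half of $S$ onto the upper half of $D_c.$ We compare $\Phi_c$ with $P_c$ by means of
$$\Psi_c=(P_c|_\R)^{-1}\circ\Phi_c|_\R .$$
The next two lemmas show that the decay of $\Psi_c'-1$ detects whether $u_c$ has finitely many poles.

\begin{Lemma}\label{finite}
If $c_n=0$ for all large $n,$ then $\Psi_c'(s)-1=O(e^{-s/2})$ as $s\to+\infty.$
\end{Lemma}

\begin{proof}
Here $P_c$ is rational and $P_c(s)=s+O(s^{-2})$ at infinity. It has a holomorphic inverse $Q$ near infinity, and $Q(w)-w$ is bounded.

\smallskip
By the extension theorem, $\Phi_c$ is continuous on $\overline S,$ tends to $\infty$ as $\re s\to+\infty,$ and sends the far right parts of the lines $\R\pm i\pi$ into the curves $P_c(\R\pm i\pi).$ For $R$ large, the function
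$$v(s)=\im\big(Q(\Phi_c(s))-s\big)$$
is therefore bounded and harmonic on $S\cap\{\re s>R\},$ and it vanishes continuously on the two horizontal sides.

\smallskip
In the variable $\zeta=e^{-s/2},$ this is a bounded harmonic function on a half-disc which vanishes on the diameter, except possibly at the center. By reflection and removal of the isolated singularity, it is harmonic near $\zeta=0.$ Its gradient with respect to $s$ is thus $O(|\zeta|).$ For large real $s,$ we have $Q(\Phi_c(s))=\Psi_c(s),$ and the Cauchy-Riemann equations give $|\Psi_c'(s)-1|=|\nabla v(s)|.$
\end{proof}

\begin{Lemma}\label{infinite}
If $c_n=1$ for infinitely many $n,$ then the inequality $|\Psi_c'(s)-1|<e^{-s/4}$ fails for arbitrarily large $s.$
\end{Lemma}

\begin{proof}
Suppose that it holds for all large $s.$ Then $\Psi_c(s)=s+d+O(e^{-s/4})$ for some $d\in\R.$ Since $P_c$ is Lipschitz on $\R,$
\begin{equation}\label{close}
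\Phi_c(s-d)-P_c(s)=O(e^{-s/4})\qquad(s\to+\infty).
\end{equation}
Consider the functions
$$E_n(z)=\Phi_c(a_n+z-d)-P_c(a_n+z)$$
on the fixed domain
$$V=\{z:\ |\re z|<2,\ 0<\im z<2,\ |z-i|>1/4\}.$$

They are holomorphic near $\overline V,$ and we claim that they are bounded on $\overline V$ uniformly in $n.$ Indeed, the harmonic function $\im\Phi_c$ is bounded on $S,$ so $\Phi_c'$ is bounded on $|\im s|\leq2.$ For $z\in\overline V,$ the point $a_n+z$ is at distance at least $1/4$ from all the points $a_j\pm i,$ so $|u_c(a_n+z)|\leq16/100.$ Hence $E_n(z)-E_n(0)$ is uniformly bounded, and $E_n(0)\to0$ by \eqref{close}.

\smallskip
On the side $[-2,2]$ of $V,$ we have $E_n=O(e^{-a_n/4})$ by \eqref{close}. The harmonic measure of this side in $V$ has a lower bound $\theta>0$ on the circle $|z-i|=1/2,$ which is a compact subset of $V.$ The maximum principle for $\log|E_n|$ gives $E_n=O(e^{-\theta a_n/4})$ on this circle.

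\smallskip
Inside the circle, $\Phi_c(a_n+z-d)$ is holomorphic. By property (1) in Theorem \ref{series},
$$\oint_{|z-i|=1/2}E_n(z)\,dz=-\pi c_ne^{-a_n^\beta}.$$
Thus $e^{-a_n^\beta}=O(e^{-\theta a_n/4})$ along infinitely many $n.$ This is impossible, because $\beta<1.$
\end{proof}

\begin{Lemma}\label{continuity}
For each fixed $s\in\R,$ the number $\Psi_c'(s)$ depends continuously on $c.$
\end{Lemma}

\begin{proof}
Let $c^\nu\to c.$ By property (2) in Theorem \ref{series}, $u_{c^\nu}\to u_c$ and $u_{c^\nu}'\to u_c'$ uniformly on $\R$ and on $\R+i\pi.$ In view of the bounds on $u_c',$ it follows that $H_{c^\nu}\to H_c$ and $(P_{c^\nu}|_\R)^{-1}\to(P_c|_\R)^{-1}$ uniformly.

\smallskip
The uniform convergence of $H_{c^\nu}$ gives both hypotheses of the kernel theorem for $D_{c^\nu}$ and $D_c.$ Since $\tanh(s/4)$ maps $S$ conformally onto the unit disc, $\Phi_{c^\nu}\to\Phi_c$ locally uniformly on $S.$ The claim follows from the formula $\Psi_c'=\Phi_c'/(P_c'\circ\Psi_c).$
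\end{proof}

\begin{proof}[Proof of Theorem \ref{riemann}]
We choose indices $n_1<n_2<\cdots$ and real numbers $t_j>j$ by induction, starting with $n_1=1.$ Suppose that $n_1,\dots,n_j$ are chosen, and let $c^j$ be the indicator sequence of these indices. By Lemma \ref{finite}, there is $t_j>j$ such that
\begin{equation}\label{test}
|\Psi_{c}'(t_j)-1|<e^{-t_j/4}
\end{equation}
holds for $c=c^j.$ By Lemma \ref{continuity}, there is $n_{j+1}>n_j$ such that \eqref{test} holds for every $c$ that agrees with $c^j$ at all indices smaller than $n_{j+1}.$

\smallskip
From now on, $c$ is the indicator sequence of $\{n_1,n_2,\dots\}.$ It satisfies \eqref{test} for every $j.$ Together with Lemma \ref{infinite}, this shows that the set
$$W=\{s>0:\ |\Psi_c'(s)-1|<e^{-s/4}\}$$
is unbounded and contains no half-line.

\smallskip
Let $\Omega$ be the image of $D_c$ under $w\mapsto1/(w+2).$ It is a bounded Jordan domain, definable in $\R_M,$ with analytic boundary outside four points. It contains $1/2.$ The function $\log|z-1/2|$ on $\partial\Omega$ is continuous, and it is definable in $\R_M$ because it involves the logarithm only on a compact subinterval of $(0,\infty).$

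\smallskip
Suppose that an o-minimal structure $\RR$ defines either a conformal map of the unit disc onto $\Omega$ or the harmonic extension of this boundary function. By Theorem \ref{Sp}, we may assume that $\RR$ defines $\exp.$ In both cases $\RR$ defines $\Omega$ and its Green function with pole at $1/2.$ In the first case this is because the automorphisms of the disc are semialgebraic. In the second, the Green function is the harmonic extension minus $\log|z-1/2|.$

\smallskip
So $\RR$ defines $D_c$ and its Green function $G$ with pole at $0.$ From $D_c$ it defines $H_c,$ and hence $u_c$ on $(1,\infty),$ by \eqref{recover}. For $s>0,$ the number $\Phi_c(s)$ is the unique $w>0$ with $e^{-G(w)}=\tanh(s/4),$ so $\Phi_c$ is definable on $(0,\infty).$ For large $s,$ the number $\Psi_c(s)$ is the unique $t>1$ with $t+u_c(t)=\Phi_c(s).$ Therefore $\RR$ defines $W\cap(R,\infty)$ for some $R.$ This set is not a finite union of points and intervals, a contradiction.
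\end{proof}

\section{An Explicit Series with Hidden Poles}

It remains to prove Theorem \ref{series}. As in \cite[Section 5]{abbnz}, the size of each term is governed by the value of $\varphi$ at the reciprocal of the distance from its poles to the real axis. Here this distance is measured in the variable $x,$ where $s=x^{-k}+i\eta.$

\begin{proof}[Proof of Theorem \ref{series}]
Take $k$ and $\beta$ from Lemma \ref{phi}, and put $\lambda=1+1/k\leq2.$

\medskip
{\bf Step 1.} {\sl There is a sequence with $a_1\geq6$ and $a_{n+1}\geq2a_n$ such that}
\begin{equation}\label{choice}
e^{-a_n^\beta}\,\varphi(a_n^\lambda)\leq\frac{2^{-n}}{100}.
\end{equation}

By Lemma \ref{phi}, there are arbitrarily large $a$ with $\varphi(a^\lambda)\leq e^{a^\beta/2}.$ We pick the $a_n$ among them, one at a time and sufficiently large. Since $\varphi\geq1$ and $a^2\leq m_2\,\varphi(a^\lambda),$ inequality \eqref{choice} also gives
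\begin{equation}\label{sums}
\sum_ne^{-a_n^\beta}\leq\frac1{100},\qquad\sum_na_n^2\,e^{-a_n^\beta}<\infty .
\end{equation}

\medskip
{\bf Step 2.} {\sl Properties {\rm(1)} and {\rm(2)} hold.}

\smallskip
We have
$$b_a(s)=\frac1{(s-a-i)(s-a+i)},\qquad b_a'(s)=-b_a(s)\Big(\frac1{s-a-i}+\frac1{s-a+i}\Big).$$
By the first formula and \eqref{sums}, the series \eqref{u} converges uniformly on each compact subset of $\C$ once finitely many terms are omitted. This gives (1).

\smallskip
Let $s=\tau+i\eta$ with $\eta\in\{0,\pi\}.$ Then $|\eta\pm1|\geq1,$ so $|b_a(s)|\leq1,$ $|b_a'(s)|\leq2$ and
$$|b_a(s)|\leq\frac1{1+(\tau-a)^2}\leq\frac{2(1+a^2)}{1+\tau^2}.$$
These bounds and \eqref{sums} give (2).

\medskip
{\bf Step 3.} {\sl Let $a\geq6$ and $\eta\in\{0,\pi\}.$ The rational function $B_a(x)=b_a(x^{-k}+i\eta)$ satisfies $|B_a|\leq4$ on the strip $|\im x|\leq1/(8ka^\lambda).$}

\smallskip
At $x=0,$ the function $B_a$ is regular and vanishes. Let $x\neq0$ be in the strip and put $w=x^{-k}.$ Then
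$$B_a(x)=\frac1{\big(w-a+i(\eta-1)\big)\big(w-a+i(\eta+1)\big)} .$$
If $|w|\geq2a,$ then $|w-a|\geq6,$ and both factors of the denominator have modulus at least $6-(\pi+1)>1.$

\smallskip
If $|w|\leq2a,$ we use the inequality $|\sin k\vartheta|\leq k|\sin\vartheta|$ with $\vartheta=\arg x.$ It yields
$$|\im w|\leq k\,|\im x|\,|x|^{-k-1}=k\,|\im x|\,|w|^\lambda\leq4ka^\lambda|\im x|\leq\frac12 .$$
Both factors then have imaginary part of modulus at least $1/2.$ In either case $|B_a(x)|\leq4.$

\medskip
{\bf Step 4.} {\sl Property {\rm(3)} holds.}

\smallskip
By Step 3 and the Cauchy inequalities, for all real $x$ and all $p\geq0,$
$$|B_a^{(p)}(x)|\leq4\,p!\,(8k)^p(a^\lambda)^p\leq4\,p!\,(8k)^p\,\varphi(a^\lambda)\,m_p .$$
Combining this with \eqref{choice}, we get
$$\sum_n|c_n|\,e^{-a_n^\beta}\sup_\R|B_{a_n}^{(p)}|\leq p!\,(8k)^p\,m_p .$$
Hence $\sum_nc_ne^{-a_n^\beta}B_{a_n}$ converges uniformly on $\R$ with all its derivatives, and its sum lies in $C^M(\R).$ This sum vanishes at $0$ and equals $u(x^{-k}+i\eta)$ for $x\neq0.$
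\end{proof}

\end{document}
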